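\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Light segments for the Born--Infeld equation]
{Light segments and solvability for the Born--Infeld equation in dimension $n\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: 35J93, 35B45, 35Q60, 53C50}
\thanks{Keywords: Born--Infeld equation, interior estimate, light segment, point charges}

\begin{abstract}
Using an auxiliary function aligned with the degenerate direction of the equation, we show that Born--Infeld minimizers with spacelike boundary values have no light segments if the charge is in $L^{n-1}$. The exponent is sharp, and this proves a conjecture of Byeon, Ikoma, Malchiodi and Mari. We also show that the minimizer solves the equation for every integrable charge, whereas for $n\ge3$ no decaying solution exists for two opposite point charges that are close to each other.
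\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the Born--Infeld equation
\begin{equation}\label{1.1}
-\Div \frac{Du}{\sqrt{1-|Du|^2}}=\rho \quad\text{in }\Omega\subset\R^n,\qquad n\ge2,
\end{equation}
where $\Omega$ is open and $\rho=\rho^+-\rho^-$ is a signed Radon measure. It describes the electrostatic potential of the charge $\rho$ in the theory of \cite{BI34}, and it prescribes the mean curvature of a graph in Minkowski space. We write
\[
v(p)=\sqrt{1-|p|^2},\qquad E(p)=\frac{p}{v(p)}=-Dv(p).
\]
A locally Lipschitz function $u$ is \emph{admissible} if $|Du|\le1$ a.e. An admissible $u$ is a \emph{minimizer} (of the Born--Infeld action) if
\begin{equation}\label{1.2}
\int_\Omega\big(v(D\psi)-v(Du)\big)\,dx\le\int_\Omega(u-\psi)\,d\rho
\end{equation}
for all admissible $\psi$ such that $\psi-u$ has compact support in $\Omega$. It is a \emph{weak solution} if $1/v(Du)\in L^1_{loc}(\Omega)$ and \eqref{1.1} holds in the sense of distributions.

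Minimizers are easy to find, but they need not solve the equation, because the constraint $|Du|\le 1$ may be active. A \emph{light segment} is a segment $[x,y]\subset\Omega$, $x\ne y$, with $|u(x)-u(y)|=|x-y|$. We denote by $S$ the union of all light segments. A \emph{light line} is a whole connected component of the intersection of $\Omega$ with a line, on which $u$ is affine with slope $\pm1$. There are no light lines in either of the two standard problems:
\begin{itemize}
\item[(a)] $\Omega$ is bounded, $u\in C(\overline\Omega)$, and the boundary values are spacelike, that is, $|u(x)-u(y)|<|x-y|$ whenever $x\neq y$ lie on $\partial\Omega$ and the open segment between them lies in $\Omega$;
\item[(b)] $\Omega=\R^n$, $n\ge3$, $\rho$ is a finite measure, and $u\to0$ at infinity.
\end{itemize}

For bounded $\rho$, Bartnik and Simon \cite{BS82} proved that every light segment extends to a light line, and that the minimizer in (a) is a strictly spacelike solution. Bonheure, d'Avenia and Pomponio \cite{BDP16} showed that in (b) a minimizer exists for every finite measure. They proved that it is a weak solution if $\rho$ is radial or locally bounded, and raised the question for general charges. In the whole space, densities in $L^q$ with $q>n$ were treated by Haarala \cite{H20} and by Bonheure and Iacobetti \cite{BI19,BI23}.

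Later, Byeon, Ikoma, Malchiodi and Mari \cite{BIMM24} solved \eqref{1.1} in the plane for a large class of measures. For $n\ge3$ and $\rho\in L^2_{loc}$ they obtained the equation away from the light segments. They also constructed minimizers with light segments, and measures whose minimizer is not a weak solution. They conjectured that light segments cannot occur in (a) if $\rho\in L^q_{loc}$ with $q>n-1$, and asked what happens for $q=n-1$. In the physical dimension $n=3$ this is the case of square integrable charges.

For finitely many point charges in $\R^3$, solvability was stated by Kiessling \cite{K12}. A gap concerning light segments between the charges was pointed out in \cite{BDP16}. Solvability is known for charges of one sign, and for charges that are small or far apart \cite{BDP16,BCF19}. To our knowledge the general case has remained open.

Our first result proves the conjecture, includes the endpoint, and gives an interior estimate.

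\begin{theorem}\label{th1.1}
Let $u$ be a minimizer in $\Omega$.

{\rm(i)} If $\rho\in L^{n-1}_{loc}(\Omega)$, then every light segment is contained in a light line. In particular, $u$ has no light segments in cases {\rm(a)} and {\rm(b)}.

{\rm(ii)} Suppose that $\Omega=B_R(0)$, $\rho\in L^q(B_R(0))$ with $n-1<q<\infty$, and $\osc u\le R/4$. Then for $x\ne y$ in $B_{R/4}(0)$,
\begin{equation}\label{1.3}
1-\frac{|u(x)-u(y)|}{|x-y|}\ge
c\,\Big(1+R^{1-\frac nq}\|\rho\|_{L^q}\Big)^{-\frac{2q}{q-n+1}}\Big(\frac{|x-y|}{R}\Big)^{\gamma},
\end{equation}
where $c$ and $\gamma$ are positive constants depending only on $n$ and $q$.
\end{theorem}

The next result identifies the equation that a minimizer satisfies.

\begin{theorem}\label{th1.2}
Let $u$ be a minimizer without light lines. Then $1/v(Du)\in L^1_{loc}(\Omega)$, the set $S$ has Lebesgue measure zero, and
\begin{equation}\label{1.4}
-\Div E(Du)=\chi\rho
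\end{equation}
for a Borel function $0\le\chi\le1$ with $\chi=1$ outside $S$. If $n=2$, then $S$ is empty. Consequently $u$ is a weak solution of \eqref{1.1} for every $\rho\in L^1_{loc}(\Omega)$, and for every measure $\rho$ when $n=2$.
\end{theorem}

For point charges and $n\geq 3$, the factor $\chi$ can be less than one.

\begin{theorem}\label{th1.3}
Let $n\ge3$, let $x^+\ne x^-$ be points of $\R^n$, and let $L=|x^+-x^-|$.

{\rm(i)} There is a constant $C(n)$ with the following property. Suppose that $\rho=a\delta_{x^+}-b\delta_{x^-}+\rho_0$, where
\begin{equation}\label{1.5}
\min\{a,b\}>C(n)L^{n-1}+|\rho_0|(\R^n).
\end{equation}
Then $[x^-,x^+]$ is a light segment of the minimizer in {\rm(b)}, and \eqref{1.1} has no weak solution in $\R^n$ that tends to zero at infinity.

{\rm(ii)} There is $a_*=a_*(n)\in(0,\infty)$ such that, for $\rho=a(\delta_{x^+}-\delta_{x^-})$ with $a>0$, such a solution exists if and only if $a\le a_*L^{n-1}$.
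\end{theorem}

\begin{remark}
For $n\ge3$ the exponent $n-1$ in Theorem \ref{th1.1} cannot be lowered; see Example \ref{ex2.2}. For $q<n$ the last factor in \eqref{1.3} cannot be dropped. Indeed, the radial solution with $\rho=|x|^{-\beta}$, $1<\beta<n/q$, has $|Du|\to1$ at the origin.
\end{remark}

\begin{remark}
The localization behind Theorem \ref{th1.1} resembles that in the proof by Chen, Han and Ou \cite{CHO16} of Heinz's interior estimate for the planar Monge--Amp\`ere equation. They localize on a box that follows an eigenvector $\tau$ of the Hessian, with a cut-off function built from $\langle x,\tau\rangle$ and $|x|^2-\langle x,\tau\rangle^2$. The coefficient matrix $I+E\otimes E$ of \eqref{1.1} also has one distinguished eigenvector, $\tau=Du/|Du|$, whose eigenvalue $v^{-2}$ is unbounded. Our auxiliary function \eqref{3.3} is built from the same two quantities, and takes the place of the radial barriers of \cite{BS82}. It therefore sees only the charge in a thin tube, which produces the exponent $n-1$. Unlike \cite{CHO16}, we freeze $\tau$ along one chord and insert the function into \eqref{1.2}, since $\rho$ cannot be differentiated.
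\end{remark}

\begin{remark}
In the proof of Theorem \ref{th1.2} the cut-off function is again adapted to the nearly light directions, this time by means of McShane's Lipschitz envelope \cite{M34}. Semiconvexity along rays is a familiar tool in Monge's transport problem \cite{EG99}. In the proof of Theorem \ref{th1.3} we use an observation from \cite{BIMM24}: adding opposite charges at the ends of a light segment does not change the minimizer. The only result that we use without proof is the existence of a minimizer in (b), from \cite{BDP16}.
\end{remark}

Section 2 contains a comparison principle and an example. In Section 3 we introduce the auxiliary function and prove Theorem \ref{th1.1}. Theorems \ref{th1.2} and \ref{th1.3} are proved in Sections 4 and 5.

\section{Comparison of minimizers}

The class of minimizers is preserved by rigid motions, by $(u,\rho)\mapsto(-u,-\rho)$, and by the scaling $u\mapsto\lambda u(\cdot/\lambda)$, which multiplies charges by $\lambda^{n-1}$. The following facts are standard (compare \cite{BS82,BDP16}). We prove them in the form needed later.

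\begin{proposition}\label{prop2.1}
{\rm(i)} Every weak solution is a minimizer.

{\rm(ii)} Let $u$ be a minimizer with charge $\rho$, and let $P\Subset\Omega$ be open. Let $\bar u$ be a weak solution with charge $\mu$ in a neighborhood of $\overline P$, with $u\le\bar u$ on $\partial P$. For $0<t\le\infty$, put $\zeta=\min\{(u-\bar u)_+,t\}$ in $P$ and $\zeta=0$ elsewhere. Then
\begin{equation}\label{2.1}
\int\zeta\,d\mu\le\int\zeta\,d\rho .
\end{equation}

{\rm(iii)} For a given $\rho$, at most one minimizer in $\R^n$ tends to zero at infinity.
\end{proposition}

\begin{proof}
The function $v$ is strictly concave on the closed unit ball, and
\begin{equation}\label{2.2}
v(p')\le v(p)-E(p)\cdot(p'-p)\qquad\text{for }|p|<1,\ |p'|\le1 .
\end{equation}
By mollification, a weak solution may be tested with any compactly supported Lipschitz function. Testing with $\psi-u$ and using \eqref{2.2} gives (i).

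For (ii), let $G=\{x\in P:0<u-\bar u<t\}$. Almost everywhere we have $D\zeta=Du-D\bar u$ in $G$ and $D\zeta=0$ outside $G$. So $u-\zeta$ is admissible, and \eqref{2.2} and \eqref{1.2} give
\[
\int\zeta\,d\mu=\int_GE(D\bar u)\cdot(Du-D\bar u)\,dx\le\int_G\big(v(D\bar u)-v(Du)\big)\,dx\le\int\zeta\,d\rho .
\]

For (iii), let $u_1,u_2$ be two such minimizers and let $\varepsilon>0$. The function $\zeta=(u_1-u_2-\varepsilon)_+$ has compact support. Compare $u_1$ with $u_1-\zeta/2$ and $u_2$ with $u_2+\zeta/2$, and add the two inequalities. This gives
\[
\int_{\{\zeta>0\}}\Big[2v\Big(\frac{Du_1+Du_2}2\Big)-v(Du_1)-v(Du_2)\Big]dx\le0 .
\]
By strict concavity $D\zeta=0$ a.e., so $\zeta=0$. Now let $\varepsilon\to0$ and exchange $u_1$ and $u_2$.
\end{proof}

The next example is of the kind constructed in \cite{BIMM24}.

\begin{example}\label{ex2.2}
Let $n\ge3$, write $x=(s,y)\in\R\times\R^{n-1}$, and let $r=|y|$. Fix an integer $j\ge3$. Choose $f\in C^2_c(\R)$ such that $|f|\le2$, $f(s)=s$ on $[-1,1]$, $|f'|<1$ outside $[-1,1]$, and $1-f'=(|s|-1)^j$ for $|s|$ slightly larger than $1$. Then $|f''|\le C(1-f'^2)^{1-1/j}$. Put
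\[
\bar u=f(s)g(r),\qquad g=(1-\sigma)_+^2,\qquad\sigma=r^2/256 .
\]
This is a compactly supported $C^{1,1}$ function, and $[-1,1]\times\{0\}$ is a light segment. For $\sigma\le1$ we have $1-g^2\ge\sigma$ and $f^2g'^2\le\sigma/4$. Hence $v=v(D\bar u)$ satisfies
\[
v^2=1-f'^2g^2-f^2g'^2\ge(1-f'^2)g^2+\tfrac34\sigma .
\]
Away from the axis, let
\[
\mu=-\Div E(D\bar u)=-\frac{\Delta\bar u}{v}-\frac{\bar u_i\bar u_l\bar u_{il}}{v^3}.
\]
This function has compact support and is bounded for $r\ge1$. For $r\le1$ we have $|D_y\bar u|+|D_y\bar u_s|\le Cr$, and so
\[
|\mu|\le\frac Cv+C\,\frac{|f''|+r^2}{v^3}\le Cv^{-1-2/j}\le Cr^{-1-2/j}.
\]
Thus $\mu\in L^1(\R^n)$, and $1/v\le C/r$ near the axis is integrable too. The flux of $E(D\bar u)$ through the cylinder $r=\varepsilon$ is $O(\varepsilon^{n-2})$, because the normal component is bounded. Therefore $\bar u$ is a weak solution in $\R^n$ with charge $\mu$, and so it is a minimizer. Given $1\le q<n-1$, we have $\mu\in L^q(\R^n)$ if $j$ is large.
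\end{example}

\section{Proof of Theorem \ref{th1.1}}

For an oriented segment $[x,y]\subset\Omega$ we define its \emph{deficit} by
\[
d(x,y)=|x-y|-\big(u(y)-u(x)\big)\ge0 .
\]
The main step is a Harnack type inequality, which says that a nearly light chord remains nearly light when it is prolonged. We fix
\[
k=16n,\qquad K=\sqrt2\,e^{2k},\qquad \bar\theta=\frac1{K\sqrt{2k}} .
\]

\begin{lemma}\label{lem3.1}
There is $c_0=c_0(n)>0$ with the following property. Let $u$ be a minimizer, $\tau$ a unit vector, $\ell>0$ and $0<\theta\le\bar\theta$. Suppose that the tube
\[
Q=\{x_0+s\tau+y:\ 0\le s\le5\ell,\ y\perp\tau,\ |y|\le K\theta\ell\}
\]
lies in $\Omega$, and that
\begin{equation}\label{3.1}
d(x_0,x_0+3\ell\tau)\le\theta^2\ell,\qquad\rho^+(Q)\le c_0\,\theta^{n-2}\ell^{n-1}.
\end{equation}
Then $d(x_0,x_0+4\ell\tau)\le K^2\theta^2\ell$.
\end{lemma}

\begin{proof}
We may assume that $x_0=0$, $u(0)=0$ and $\ell=1$. Write
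\[
s=\langle x,\tau\rangle,\qquad r^2=|x|^2-\langle x,\tau\rangle^2,\qquad f(x)=s-u(x).
\]
Then $f(s\tau)=d(0,s\tau)$. Suppose that $f(3\tau)\le\theta^2$ and $f(4\tau)>K^2\theta^2$. We will bound $\rho^+(Q)$ from below.

The function $u$ is $1$-Lipschitz on the convex set $Q$, and $|x-s_0\tau|\le|s-s_0|+r^2/2$ when $|s-s_0|\ge1$. Taking $s_0=0,3,4$, we find that in $Q$
\begin{equation}\label{3.2}
\begin{aligned}
f&\ge-r^2/2&&\text{for } s\ge1,\\
f&\le\theta^2+r^2/2&&\text{for } s\le2,\\
f&>K^2\theta^2-r^2/2&&\text{for } s=5 .
\end{aligned}
\end{equation}
We introduce the auxiliary function
\begin{equation}\label{3.3}
\eta(x)=\theta^2\big(e^{k(\langle x,\tau\rangle-1)}-1\big)-\big(|x|^2-\langle x,\tau\rangle^2\big)
\end{equation}
on the region
\[
P=\big\{1<s<5,\ \ r^2<2\theta^2(e^{k(s-1)}-1)\big\}\subset Q,
\]
and we set $\bar u=s-\eta$. Then $u-\bar u=\eta-f$. By the first line of \eqref{3.2},
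\begin{equation}\label{3.4}
u-\bar u\le\theta^2(e^{k(s-1)}-1)-r^2/2\le K^2\theta^2\quad\text{in }\overline P .
\end{equation}
In particular $u\le\bar u$ on the curved part of $\partial P$. By the third line of \eqref{3.2}, the same holds on $\partial P\cap\{s=5\}$.

Next we compute the charge of $\bar u$. Let $A=k\theta^2e^{k(s-1)}$. On $\overline P$ we have $0<A\le\frac14$ and $r^2\le2A/k$. Also $D\bar u=(1-A)\tau+2y$, where $y=x-s\tau$. Hence
\[
V^2:=1-|D\bar u|^2=2A-A^2-4r^2\in[A,2A].
\]
So $\bar u$ is smooth with $|D\bar u|<1$ near $\overline P$. Moreover,
\[
\Delta\bar u=2(n-1)-kA,\qquad\bar u_i\bar u_j\bar u_{ij}=-kA(1-A)^2+8r^2 .
\]
Since $k=16n$, it follows that
\begin{align*}
V^3\Div E(D\bar u)&=V^2\Delta\bar u+\bar u_i\bar u_j\bar u_{ij}\\
&\le4(n-1)A-9nA+\frac An\le-5nA .
\end{align*}
As $V^3\le3A^{3/2}$, we obtain
\begin{equation}\label{3.5}
\mu:=-\Div E(D\bar u)\ge A^{-1/2}\quad\text{in }\overline P .
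\end{equation}

Let $\zeta=(u-\bar u)_+$ in $P$. The cylinder $\{3/2\le s\le2,\ r\le\theta\}$ lies in $P$. On it, the second line of \eqref{3.2} and \eqref{3.5} give
\[
\zeta\ge\theta^2\big(e^{k/2}-\tfrac72\big)\ge\theta^2,\qquad\mu\ge(ke^k)^{-1/2}\,\theta^{-1}.
\]
Since $\mu>0$ in all of $P$, Proposition \ref{prop2.1}(ii) and \eqref{3.4} yield
\[
c_1\theta^n\le\int_P\zeta\mu\,dx\le\int_P\zeta\,d\rho\le K^2\theta^2\rho^+(Q),
\]
with $c_1=c_1(n)>0$. This contradicts \eqref{3.1} if $c_0=c_1/(2K^2)$.
\end{proof}

We now prove part (i). Suppose that a light segment, along which $u$ increases in the direction $\tau$, ends at a point $z\in\Omega$ and cannot be prolonged beyond $z$. Fix a small $\ell>0$ and let $x_0=z-3\ell\tau$. Then $d(x_0,z)=0$ and $d(x_0,z+\ell\tau)>0$. So the conclusion of Lemma \ref{lem3.1} fails for all small $\theta$, and the corresponding tubes $Q_\theta$ satisfy
\begin{equation}\label{3.6}
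\rho^+(Q_\theta)>c_0\,\theta^{n-2}\ell^{n-1}.
\end{equation}
This holds for any measure $\rho$. If $\rho\in L^{n-1}_{loc}$, then H\"older's inequality gives
\[
\rho^+(Q_\theta)\le\|\rho\|_{L^{n-1}(Q_\theta)}|Q_\theta|^{\frac{n-2}{n-1}}=o(\theta^{n-2})\quad\text{as }\theta\to0,
\]
which contradicts \eqref{3.6}. The lower end of the segment is treated by passing to $(-u,-\rho)$. This proves (i).

For part (ii), let $\tau=(y-x)/|y-x|$ and $\ell_j=\frac13(\frac43)^j|x-y|$. Let $N\ge0$ be the largest integer with $3\ell_N\le R/2$. Then $R/8<\ell_N\le R/6$, and the bound on $\osc u$ gives
\begin{equation}\label{3.7}
d(x,x+3\ell_N\tau)\ge3\ell_N-R/4>\ell_N .
\end{equation}
Put $\alpha=1-\frac{n-1}q>0$, and fix $\Lambda\ge K$ with $\Lambda^\alpha\ge(\frac43)^{n/q}$. For a small constant $c_2=c_2(n,q)\le\bar\theta$, set
\[
\theta_*=c_2\big(1+R^{1-\frac nq}\|\rho\|_{L^q}\big)^{-1/\alpha},\qquad\theta_j=\Lambda^{j-N}\theta_* .
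\]
For $0\le j<N$, let $Q_j$ be the tube of Lemma \ref{lem3.1} with data $x,\tau,\ell_j,\theta_j$. It has length at most $5R/8$ and radius at most $R/64$, so it lies in $B_R(0)$. By H\"older's inequality and the choice of $\Lambda$,
\[
\frac{\rho^+(Q_j)}{\theta_j^{n-2}\ell_j^{n-1}}\le C\|\rho\|_{L^q}\,\ell_j^{1-\frac nq}\theta_j^\alpha\le C\|\rho\|_{L^q}R^{1-\frac nq}\theta_*^\alpha\le c_0,
\]
provided $c_2$ is small enough.

If $d(x,y)\le\theta_0^2\ell_0$, then Lemma \ref{lem3.1} and induction give $d(x,x+3\ell_j\tau)\le\theta_j^2\ell_j$ for all $j\le N$. For $j=N$ this contradicts \eqref{3.7}. Hence
\[
d(x,y)>\tfrac13\,\theta_*^2\Lambda^{-2N}|x-y| .
\]
Since $(\frac43)^N\le R/|x-y|$, we have $\Lambda^{-2N}\ge(|x-y|/R)^\gamma$ with $\gamma=2\log\Lambda/\log\frac43$. The same bound holds for $d(y,x)$, and \eqref{1.3} follows. \qed

\section{Proof of Theorem \ref{th1.2}}

In this section $v$ and $E$ stand for $v(Du)$ and $E(Du)$ unless an argument is shown. The first lemma is known in cases (a) and (b) \cite{BDP16,BIMM24}. We give a local proof.

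\begin{lemma}\label{lem4.1}
If the minimizer $u$ has no light lines, then $1/v\in L^1_{loc}(\Omega)$.
\end{lemma}

\begin{proof}
Fix $x_0\in\Omega$. Call a unit vector $\xi$ ascending (respectively descending) if $u(x_0+t\xi)=u(x_0)+t$ (respectively $u(x_0)-t$) for all $t>0$ with $[x_0,x_0+t\xi]\subset\Omega$. By the Lipschitz bound near $x_0$, an ascending and a descending vector must be opposite, and then they produce a light line. So, after a change of sign, we may assume that there is no descending vector.

For each $\xi$, the set of $t>0$ such that
\[
[x_0,x_0+t\xi]\subset\Omega,\qquad u(x_0+t\xi)>u(x_0)-t
\]
is then a nonempty interval. For fixed $t$ both conditions are open in $\xi$. A partition of unity on the sphere gives a continuous selection $t(\xi)$ from these intervals. The open set $W=\{x_0+t\xi:|\xi|=1,\ 0\le t<t(\xi)\}$ is relatively compact in $\Omega$. For some $\delta>0$ it contains $\overline{B_\delta(x_0)}$, and $u>u(x_0)+2\delta-|x-x_0|$ on $\partial W$. Put
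\[
\psi=\max\big\{u,\ u(x_0)+2\delta-\max\{|x-x_0|,\delta\}\big\}\quad\text{in }W,
\]
and $\psi=u$ outside $W$. Then $\psi$ is admissible and is constant in $B_\delta(x_0)$.

Apply \eqref{1.2} to $u_t=(1-t)u+t\psi$. The quotients $(v(Du_t)-v)/t$ have integrals over $W$ that are bounded above, and by concavity they are at least $-1$. In $B_\delta(x_0)$ they converge to $|Du|^2/v\in[0,\infty]$ as $t\to0$. By Fatou's lemma, $1/v=v+|Du|^2/v$ is integrable in $B_\delta(x_0)$.
\end{proof}

In particular $|Du|<1$ a.e. The set $S$ is $\sigma$-compact, and $|Du|=1$ at each point of $S$ where $u$ is differentiable. So $|S|=0$.

Now let $B\Subset\Omega$ be a ball, let $0\le\eta\in C_c^\infty(B)$ be nonzero, and let $M=\sup|D\eta|$. The variation $u-\varepsilon\eta$ need not be admissible. We replace it by
\begin{equation}\label{4.1}
\psi(x)=\max_{y\in\overline B}\big\{u(y)-\varepsilon\eta(y)-|x-y|\big\},\qquad x\in\overline B .
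\end{equation}
This function is $1$-Lipschitz and satisfies $u-\varepsilon\eta\le\psi\le u$. Extended by $u$ outside $B$, it is a competitor in \eqref{1.2}. Put
\[
g=\psi-(u-\varepsilon\eta)\ge0,\qquad U=U_\varepsilon=\{g>0\}\subset\{\eta>0\}.
\]
If $y$ is a maximizer in \eqref{4.1}, then
\begin{equation}\label{4.2}
g(x)=-d(x,y)+\varepsilon\big(\eta(x)-\eta(y)\big)\le\varepsilon M|x-y| .
\end{equation}
The next lemma shows that this correction costs nothing to first order.

\begin{lemma}\label{lem4.2}
As $\varepsilon\to0$, we have $|U_\varepsilon|\to0$ and $\int_{U_\varepsilon}v\,dx=o(\varepsilon)$. Moreover, $|D\psi|=1$ a.e. in $U_\varepsilon$.
\end{lemma}

\begin{proof}
At $x\in U$, the function $\psi$ is touched from below by a cone whose vertex $y$ satisfies $|x-y|\ge g(x)/(\varepsilon M)>0$. So $|D\psi|=1$ wherever $\psi$ is differentiable in $U$.

Near a point $x_1\in U$, the function $\psi$ is the supremum of functions $\mathrm{const}-|x-y|$ whose vertices are at distance at least $(1-o(1))g(x_1)/(\varepsilon M)$. Here $o(1)$ tends to zero as the neighborhood shrinks. Each of these functions has Laplacian $-(n-1)/|x-y|$, and a constant lower bound for the Laplacian passes to a continuous supremum. Since $g$ is continuous, we get
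\[
\Delta\psi\ge-\frac{(n-1)\varepsilon M}{g}\quad\text{in }U
\]
in the sense of distributions. Testing with $(g-\delta)_+$ and letting $\delta\to0$ gives
\[
\int_UD\psi\cdot Dg\,dx\le(n-1)\varepsilon M|U| .
\]
On the other hand, a.e. in $U$,
\[
D\psi\cdot Dg=1-D\psi\cdot Du+\varepsilon D\psi\cdot D\eta\ge1-|Du|-\varepsilon M\ge\frac{v^2}2-\varepsilon M .
\]
Therefore
\begin{equation}\label{4.3}
\int_Uv^2\,dx\le2nM\varepsilon|U| .
\end{equation}
H\"older's inequality gives $|U|^3\le\int_Uv^2\,(\int_Uv^{-1})^2$. With \eqref{4.3} and the Cauchy--Schwarz inequality, this yields
\[
|U|\le\sqrt{2nM\varepsilon}\int_U\frac{dx}v,\qquad
\int_Uv\,dx\le\sqrt{2nM\varepsilon}\,|U|\le2nM\varepsilon\int_U\frac{dx}v .
\]
By Lemma \ref{lem4.1}, the first inequality shows that $|U_\varepsilon|\to0$. Then $\int_{U_\varepsilon}v^{-1}\to0$, and the second inequality completes the proof.
\end{proof}

We return to the proof of Theorem \ref{th1.2}. In $U$ we have $v(D\psi)=0$ a.e. In $B\setminus U$ we have $D\psi=Du-\varepsilon D\eta$ a.e., and for $\varepsilon\le 1$,
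\[
\frac{|v(D\psi)-v|}{\varepsilon}\le\frac{\big||D\psi|^2-|Du|^2\big|}{\varepsilon v}\le\frac{2M+M^2}{v}.
\]
By Lemma \ref{lem4.2} and dominated convergence,
\begin{equation}\label{4.4}
\frac1\varepsilon\int_B\big(v(D\psi)-v\big)\,dx\longrightarrow\int_BE\cdot D\eta\,dx .
\end{equation}

Next, $(u-\psi)/\varepsilon=\eta-g/\varepsilon$ lies between $0$ and $\eta$. Let $x\in B\setminus S$, and let $y_\varepsilon$ be a maximizer in \eqref{4.1}. By \eqref{4.2}, $d(x,y_\varepsilon)\le\varepsilon\eta(x)\to0$. No light segment contains $x$, so $y_\varepsilon\to x$. Then \eqref{4.2} gives $g(x)/\varepsilon\to0$. Thus $(u-\psi)/\varepsilon\to\eta$ at every point outside $S$. From \eqref{1.2} and \eqref{4.4} we conclude that
\[
\int E\cdot D\eta\,dx\le\int_{\Omega\setminus S}\eta\,d\rho+\int_S\eta\,d\rho^+ .
\]
The same argument for $(-u,-\rho)$ gives
\[
\int E\cdot D\eta\,dx\ge\int_{\Omega\setminus S}\eta\,d\rho-\int_S\eta\,d\rho^- .
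\]
By a partition of unity, both inequalities hold for all $0\le\eta\in C_c^\infty(\Omega)$. So $-\Div E-\rho|_{\Omega\setminus S}$ is a measure lying between $-\rho^-|_S$ and $\rho^+|_S$. As $\rho^+$ and $\rho^-$ are mutually singular, this is \eqref{1.4}. If $\rho\in L^1_{loc}$, then $|\rho|(S)=0$ and $\chi\rho=\rho$.

Finally, let $n=2$, and suppose that there is a light segment. After a rigid motion, a scaling and the addition of a constant, $u(s,0)=s$ for $0\le s\le3$. Let $f=s-u$. As in \eqref{3.2}, $|f(s,y)|\le y^2/2$ for $1\le s\le2$ and small $|y|$. Since $v^2\le2f_s$, Jensen's inequality gives, for a.e. small $y$,
\[
\int_1^2\frac{ds}{v(Du(s,y))}\ge\Big(\int_1^2 2f_s\,ds\Big)^{-1/2}\ge\frac1{\sqrt2\,|y|}.
\]
This is not integrable in $y$, contrary to Lemma \ref{lem4.1}. So $S$ is empty. \qed

\section{Proof of Theorem \ref{th1.3}}

For a finite measure $\rho$, let $u_\rho$ be the minimizer in (b). It exists by \cite{BDP16} and is unique by Proposition \ref{prop2.1}(iii). By Proposition \ref{prop2.1}(i), a weak solution that tends to zero at infinity must equal $u_\rho$. Every admissible $\psi$ on $\R^n$ satisfies $\psi(x^+)-\psi(x^-)\le L$. Hence \eqref{1.2} gives the observation of \cite{BIMM24}:
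\begin{equation}\label{5.1}
u_\rho(x^+)-u_\rho(x^-)=L\quad\Longrightarrow\quad u_{\rho+\varepsilon(\delta_{x^+}-\delta_{x^-})}=u_\rho\ \text{ for all }\varepsilon>0 .
\end{equation}

We first prove (i). Take Example \ref{ex2.2} with $j=3$, and move and rescale it so that its light segment goes from $x^-$ to $x^+$. We obtain a compactly supported weak solution $\bar u$, with charge $\mu$, such that
\[
\bar u(x^+)-\bar u(x^-)=L,\qquad\|\mu\|_{L^1}=C(n)L^{n-1}.
\]
This defines $C(n)$. Assume \eqref{1.5}, and let $u=u_\rho$ and $h=u-\bar u$.

Suppose that $u(x^+)-u(x^-)<L$. Then $h(x^+)<h(x^-)$, so either $h(x^-)>0$ or $h(x^+)<0$. In the first case, choose $c,t>0$ with
\[
h(x^+)<c<c+t<h(x^-).
\]
Let $P$ be a ball containing $x^\pm$, so large that $h<c$ on $\partial P$. Apply Proposition \ref{prop2.1}(ii) with $\bar u+c$ in place of $\bar u$. The function $\zeta$ satisfies $0\le\zeta\le t$, $\zeta(x^-)=t$ and $\zeta(x^+)=0$. So \eqref{2.1} gives
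\[
-t\,C(n)L^{n-1}\le\int\zeta\mu\,dx\le\int\zeta\,d\rho\le-bt+t\,|\rho_0|(\R^n),
\]
which contradicts \eqref{1.5}. In the second case we apply the same argument to $-u$ and $-\bar u$, and obtain the contradiction with $a$ in place of $b$. Thus $u(x^+)-u(x^-)=L$.

For small $\varepsilon>0$, the measure $\rho'=\rho-\varepsilon(\delta_{x^+}-\delta_{x^-})$ also satisfies \eqref{1.5}. By what we have just proved and by \eqref{5.1}, $u=u_{\rho'}$. Theorem \ref{th1.2}, applied with $\rho'$, shows that the measure $-\Div E(Du)$ has mass at most $\rho'(\{x^+\})=\rho(\{x^+\})-\varepsilon$ at $x^+$. So $u$ is not a weak solution with charge $\rho$, and (i) follows.

For (ii), we may assume that $x^\pm=\pm e_1/2$. Write $u_a$ for the minimizer with charge $a(\delta_{x^+}-\delta_{x^-})$. Call $a\ge0$ \emph{saturated} if $u_a(x^+)-u_a(x^-)=1$. All large $a$ are saturated by (i). By \eqref{5.1}, the saturated values form a half-line, on which $u_a$ is a fixed function $u_\infty$. This function is odd in $x_1$, by uniqueness. So Theorem \ref{th1.2} gives
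\[
-\Div E(Du_\infty)=a_*(\delta_{x^+}-\delta_{x^-}),
\]
where $0\le a_*\le a$ for every saturated $a$. Since weak solutions are minimizers, $u_\infty=u_{a_*}$. Hence the saturated values are exactly those with $a\ge a_*$, and $a_*>0$ because $u_0=0$. It follows that a solution exists for $a=a_*$, and that none exists for $a>a_*$.

Let $0<a<a_*$, and suppose that $u_a$ has a light segment. Since $u_a$ is bounded, its maximal extension has two endpoints. Inequality \eqref{3.6} holds for every small $\ell$, so the upper endpoint lies in the support of $\rho^+$. Likewise the lower endpoint lies in the support of $\rho^-$. The segment is therefore $[x^-,x^+]$, and $a$ is saturated, a contradiction. So $S$ is empty, and $u_a$ is a weak solution by Theorem \ref{th1.2}. \qed

\begin{remark}
For $a>a_*L^{n-1}$, the field $E(Du)$ carries only the charge $a_*L^{n-1}$. The remainder is the divergence of a constant flux concentrated on the segment between the two charges. The role of the dimension is visible in Example \ref{ex2.2}: near a light segment the field has size $1/r$, which is integrable across the segment exactly when $n\ge3$. Our argument does not give the numerical value of $a_*$.
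\end{remark}

\begin{thebibliography}{99}

\bibitem{BS82} R. Bartnik and L. Simon, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. 87 (1982), 131--152.

\bibitem{BCF19} D. Bonheure, F. Colasuonno and J. F\"oldes, \emph{On the Born--Infeld equation for electrostatic fields with a superposition of point charges}, Ann. Mat. Pura Appl. 198 (2019), 749--772.

\bibitem{BDP16} D. Bonheure, P. d'Avenia and A. Pomponio, \emph{On the electrostatic Born--Infeld equation with extended charges}, Comm. Math. Phys. 346 (2016), 877--906.

\bibitem{BI19} D. Bonheure and A. Iacobetti, \emph{On the regularity of the minimizer of the electrostatic Born--Infeld energy}, Arch. Ration. Mech. Anal. 232 (2019), 697--725.

\bibitem{BI23} D. Bonheure and A. Iacobetti, \emph{A sharp gradient estimate and $W^{2,q}$ regularity for the prescribed mean curvature equation in the Lorentz--Minkowski space}, Arch. Ration. Mech. Anal. 247 (2023).

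\bibitem{BI34} M. Born and L. Infeld, \emph{Foundations of the new field theory}, Proc. Roy. Soc. London Ser. A 144 (1934), 425--451.

\bibitem{BIMM24} J. Byeon, N. Ikoma, A. Malchiodi and L. Mari, \emph{Existence and regularity for prescribed Lorentzian mean curvature hypersurfaces, and the Born--Infeld model}, Ann. PDE 10 (2024).

\bibitem{CHO16} C. Chen, F. Han and Q. Ou, \emph{The interior $C^2$ estimate for the Monge--Amp\`ere equation in dimension $n=2$}, Anal. PDE 9 (2016), 1419--1432.

\bibitem{EG99} L. C. Evans and W. Gangbo, \emph{Differential equations methods for the Monge--Kantorovich mass transfer problem}, Mem. Amer. Math. Soc. 137 (1999), no. 653.

\bibitem{H20} A. Haarala, \emph{The electrostatic Born--Infeld equations with integrable charge densities}, preprint, 2020.

\bibitem{K12} M. K.-H. Kiessling, \emph{On the quasi-linear elliptic PDE $-\nabla\cdot(\nabla u/\sqrt{1-|\nabla u|^2})=4\pi\sum_ka_k\delta_{s_k}$ in physics and geometry}, Comm. Math. Phys. 314 (2012), 509--523.

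\bibitem{M34} E. J. McShane, \emph{Extension of range of functions}, Bull. Amer. Math. Soc. 40 (1934), 837--842.

\end{thebibliography}
\end{document}
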